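# Rigidity of small breathers: an arithmetic approach to exponentially small splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small breathers of the Klein–Gordon equation $u_{tt}-u_{xx}+V'(u)=0$ in the focusing case. They exist to all orders of perturbation theory, so any obstruction is exponentially small. We prove that, among all polynomial and trigonometric polynomial potentials with at most double zeros, the sine-Gordon potential is the only one with arbitrarily small single-bump breathers of bounded period. We assume neither parity nor closeness to sine-Gordon, and we compute no Stokes constant. For any analytic potential, we first show that small breathers force infinitely many resonant coefficients of a formal series to vanish exactly. This step uses a Borel transform that depends on the unfolding parameter. We then analyze the resulting algebraic conditions $p$-adically.

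## 1. Introduction

This paper is about the equation
$$u_{tt}-u_{xx}+V'(u)=0,\qquad V'(u)=u-N(u),\qquad N(u)=\sum_{n\ge2}c_nu^n,\tag{1.1}$$
with $(x,t)\in\mathbb R^2$. The potential $V$ is real-analytic near $0$, and $V(0)=0$. We work in the focusing case
$$\gamma:=3c_3+\tfrac{10}3c_2^2>0.\tag{1.2}$$
Then (1.1) has formal solutions $\sqrt{8/\gamma}\,\epsilon\operatorname{sech}(\epsilon x)\cos\omega t+\cdots$, with $\omega^2=1-\epsilon^2$, to all orders in $\epsilon$.

A *breather* is a nonzero real $C^2$ solution, $T$-periodic in $t$, such that $\int_0^T(u^2+u_t^2+u_x^2)\,dt\to0$ as $x\to\pm\infty$. Let $m(x)$ be the $L^2$-norm of $u(x,\cdot)$ over a period, and let $\sigma\in(0,1)$. Adapting [9], we call $u$ *$\sigma$-single-bump* if
$$m(x_2)>\sigma\min\{m(x_1),m(x_3)\}\quad\text{whenever }x_1<x_2<x_3.$$
We say that $V$ *has small breathers* if, for some $\sigma$, there is a sequence of $\sigma$-single-bump breathers with bounded periods and $\sup|u|\to0$. The sine-Gordon potential $1-\cos u$ has small breathers, namely $4\arctan\big(\epsilon\cos\omega t/(\omega\cosh\epsilon x)\big)$.

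Our main result is the converse.

**Theorem 1.1.** *Let $V$ be a polynomial or a trigonometric polynomial as in (1.1) and (1.2), with no complex zero of multiplicity greater than two. Then $V$ has small breathers if and only if*
$$V(u)=c^{-2}(1-\cos cu)\quad\text{for some }c>0.$$

The condition on the zeros is automatic for potentials of degree at most four, for even potentials of degree six, and for double sine-Gordon potentials.

The proof has an analytic half and an algebraic half. They meet in a formal series. Put $P=e^{-\epsilon x+i\omega t}$, $Q=e^{-\epsilon x-i\omega t}$ and $\lambda=\epsilon^2=1-\omega^2$. Then
$$U=P+Q+\sum_{a+b\ge2}U_{a,b}(\lambda)P^aQ^b$$
solves (1.1) formally if and only if
$$d_{a,b}\,U_{a,b}=[N(U)]_{a,b},\qquad d_{a,b}:=1-(a-b)^2-4ab\lambda.\tag{1.3}$$
Here $[\cdot]_{a,b}$ is the coefficient of $P^aQ^b$. This recursion defines rational functions $U_{a,b}(\lambda)$. For fixed $a-b\ge2$, the resonances $d_{a,b}=0$ accumulate at $\lambda=0$ from the negative side. We consider the following property.

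> **(R)** For every $K>0$ there is a $\lambda_0>0$ such that no $U_{a,b}$ has a pole at a point $\lambda\in(-\lambda_0,0)$ with $(a+b)^2|\lambda|\le K^2$.

**Theorem 1.2.** *Every real-analytic potential that satisfies (1.2) and has small breathers has property (R).*

**Theorem 1.3.** *Let $V=u^2/2+\mathcal O(u^3)$ have complex coefficients and no zero of multiplicity greater than two.*

1. *If $V$ is a polynomial of degree at least three, then (R) fails.*
2. *If $V=\sum_{|l|\le q}v_le^{lu}$ with $v_qv_{-q}\ne0$ and (R) holds, then $V=q^{-2}(\cosh qu-1)$.*

Property (R) is invariant under $V(u)\mapsto c^2V(u/c)$, $c\in\mathbb C\setminus\{0\}$. Hence these two theorems imply Theorem 1.1.

Theorem 1.2 also confines all analytic potentials with small breathers to a countable union of finite-dimensional sets:

**Corollary 1.4.** *There are universal polynomials $\Pi_n$ with rational coefficients such that every potential as in Theorem 1.2 satisfies $c_n=\Pi_n(c_2,\dots,c_{n-1})$ for all sufficiently large $n$.*

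*Proof.* Take $a+b=n$ with $a-b\in\{2,3\}$. For large $n$, (R) implies that $[N(U)]_{a,b}$ vanishes at the zero of $d_{a,b}$. Its constant Laurent coefficient there is $\binom na c_n$ plus a rational polynomial in $c_2,\dots,c_{n-1}$. ∎

### 1.1. Breathers and exponentially small splitting

If $x$ is viewed as time, a small breather is a homoclinic orbit born in a local bifurcation with infinitely many oscillatory directions. Segur and Kruskal [16] argued by formal asymptotics that this connection splits in the $\phi^4$ model.

Gomide, Guardia, Seara and Zeng [9] proved an asymptotic formula for the splitting when $N$ is odd. It excludes small single-bump breathers whenever a Stokes constant is nonzero, and they show that this holds for an open and dense set of nonlinearities. Deciding it for a given equation is a separate problem. For the zero-Hopf bifurcation, such constants have been bounded away from zero with computer assistance [3].

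Rigidity of sine-Gordon is known in a perturbative sense. Denzler [8] and Birnir, McKean and Weinstein [5] showed that its family of breathers does not persist under nontrivial analytic deformations of the equation. Kichenassamy [10] singled out sine-Gordon among equations with breathers of a prescribed form. Small breathers that are odd in $x$ were excluded in [12].

### 1.2. From inner problems to resonances

Our starting point is the work of Kristiansen [13]. It identifies the inner problem of a local bifurcation with the unperturbed system, and solves it in a convolution algebra of Fourier series built on [6]. We deform this algebra so that it describes the whole unfolding. For real $\epsilon$, the deformed product is a Fourier convolution. For imaginary $\epsilon$, it restricts to the Cauchy product in (1.3). Watson's lemma then carries the absence of splitting from $\lambda>0$ to $\lambda<0$.

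Links between Stokes phenomena and accumulating resonances are known for planar saddle-nodes [14, 15]. An unfolded Borel–Laplace transform for ordinary differential equations was developed by Klimeš [11]. The resonant numerators in (1.3) are tree-level scattering amplitudes, whose vanishing for sine-Gordon is classical in physics [2]. The additional step here is arithmetic: we show that these numbers cannot all vanish by taking their order close to a multiple of a large prime.

### 1.3. Discussion

As in [9], multi-bump breathers are not excluded. Unlike [9], we keep the period bounded and give no formula for the size of the splitting. The condition on the zeros of $V$ is used only in Section 6, and we have not been able to remove it. For general analytic potentials, we prove Theorem 1.2 and Corollary 1.4 but no classification.

### 1.4. Outline

Section 2 extends small breathers to complex $x$. Section 3 introduces the deformed convolution algebra, and Section 4 proves Theorem 1.2. Section 5 derives $p$-adic integrality from (R), and Section 6 proves Theorem 1.3. The last two sections are independent of Sections 2–4.

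## 2. Small breathers in the complex domain

In Sections 2–4, we fix a sequence $u^j$ as in the definition of small breathers. We rescale $u$ so that $\gamma=2$. With $\omega=2\pi/T$ and $\theta=\omega t$, the equation reads
$$u''=Lu-N(u),\qquad L=1+\omega^2\partial_\theta^2,\qquad ()'=\partial_x.\tag{2.1}$$
The operator $L$ multiplies $e^{ik\theta}$ by $\kappa_k^2:=1-k^2\omega^2$. We write $u_k$ for Fourier coefficients, $\langle\cdot\rangle$ for the mean over $\theta$, and $\|\cdot\|$ for the corresponding $L^2$-norm.

### 2.1. Decay and symmetry

**Lemma 2.1.** *Every breather decays exponentially in $H^1(\mathbb T)$ as $x\to\pm\infty$.*

*Proof.* Write $u=a+q+h+c$. Here $a=Ae^{ik\theta}+\text{c.c.}$ is the component in $\ker L$ (zero if the kernel is trivial), and $q=c_2L^{-1}a^2$. The terms $h$ and $c$ lie in the positive and negative spectral subspaces of $L$.

The quantity $\langle u'^2-uLu+2\int_0^uN\rangle$ is conserved, so it is zero. Expanding it gives
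$$\|u'\|^2-\langle cLc\rangle+\gamma|A|^4=\langle hLh\rangle+o(|A|^4+\|h\|^2+\|c\|^2)$$
as $|x|\to\infty$. Hence $\|u'\|+\|c\|_{H^1}+|A|^2=\mathcal O(\|h\|)$. Projecting (2.1) now gives $h''=Lh+o(\|h\|)$. Therefore $(\|h\|^2)''\ge\text{const}\cdot\|h\|^2$ for large $|x|$, with a positive constant, and $h$ decays exponentially. ∎

Let $\rho>0$ differ from all real $\kappa_k$. On a right half-line or on $\mathbb R$, a right inverse of $\partial_x^2-L$ is
$$(G_\rho F)_k(x)=\begin{cases}-\dfrac1{2\kappa_k}\displaystyle\int e^{-\kappa_k|x-s|}F_k(s)\,ds,&\kappa_k>\rho,\\[2mm]\displaystyle\int_x^\infty\frac{\sinh\kappa_k(s-x)}{\kappa_k}F_k(s)\,ds,&\text{otherwise.}\end{cases}$$
It is bounded for the norm $\sup e^{\rho x}\|F(x)\|$. The bound depends only on the distance from $\rho$ to $0$ and to the real $\kappa_k$. On $\mathbb R$, $G_\rho F$ is the only solution of finite norm. On a half-line, one may add the solutions $e^{-\kappa_kx+ik\theta}$ with $\kappa_k>\rho$.

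Let $\epsilon=\kappa_{k_0}$ be the smallest positive $\kappa_k$. The difference $d$ of two exponentially decaying solutions satisfies $d''-Ld=gd$, where $g$ decays exponentially. Applying $G_\rho$ repeatedly with increasing $\rho$ gives two facts:

- $e^{\epsilon x}d(x)$ has a limit in the span of $e^{\pm ik_0\theta}$ as $x\to+\infty$.
- If this limit is zero, then $d=\mathcal O(e^{-\rho x})$ for every $\rho$ below the next real $\kappa_k$.

We call $\lim e^{\epsilon x}u(x)$ the *tail* of $u$.

**Lemma 2.2.** *For large $j$, we may assume that $\omega_j^2=1-\epsilon_j^2$ with $\epsilon_j\to0$, and that $u^j$ is even in $\theta$ with tail $4\epsilon_j\cos\theta$. Moreover, $u^j(2x_c-x,\theta+\theta_c)=u^j(x,\theta)$ for some $x_c,\theta_c$ depending on $j$.*

*Proof.* Suppose that $\epsilon_j\ge\epsilon_0>0$ along a subsequence. Then $u^j=-G_{\epsilon_0/2}N(u^j)$, which forces $u^j=0$ once $\sup|u^j|$ is small. So $\epsilon_j\to0$ and $k_0\ge1$.

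Let $\omega_j\ge\omega_*>0$. The next real exponent is at least $\omega_*$. The same argument with $G_{\omega_*/2}$ shows that two sufficiently small breathers with frequency $\omega_j$ and equal tails coincide, and that the tail of $u^j$ is nonzero.

It follows that $u^j$ has period $2\pi/k_0$ in $\theta$, so we may take $k_0=1$. Translations in $x$ and $\theta$ normalize the tail. The symmetries follow by comparing $u^j$ with $u^j(x,-\theta)$ and with a translate of $u^j(-x,\theta)$. ∎

### 2.2. Extension to sectors

From now on, $\omega^2=1-\epsilon^2$ with $0<\epsilon\le\frac14$. The real exponents are then $\epsilon$ and $1$. Put
$$S(x)=\epsilon\operatorname{sech}\epsilon x,\qquad\ell=\frac\pi{2\epsilon},\qquad D(x_0,\alpha)=\{|\arg(x-x_0)|\le\alpha\},$$
with $x_0\in\mathbb R$ and $0<\alpha\le\pi/4$. The poles of $S$ nearest to the real axis are $\pm i\ell$.

**Lemma 2.3.** *There is a $\delta_0>0$ with the following property. Let $\tilde u$ be a holomorphic solution of (2.1) on $D(x_0,\alpha)$ with $\|\tilde u\|_{H^2}\le\delta_0$. Let $u$ be a solution on $[x_0,\infty)$ with $|u|\le\delta_0$. Suppose that both decay exponentially on $[x_0,\infty)$ and have the same tail. Then $u$ extends holomorphically to $D(x_0,\alpha)$, and*
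$$\|u-\tilde u\|_{H^2}\le e^{-\operatorname{Re}(x-x_0)/2}.$$

*Proof.* The difference $d=u-\tilde u$ is $\mathcal O(e^{-x/2})$. Hence, for some $\beta\in\mathbb C$,
$$d=\beta e^{-(x-x_0)}-G_{1/2}[N(\tilde u+d)-N(\tilde u)].$$
The Lipschitz constant of $N$ is $\mathcal O(\delta_0)$, so $\sup e^{(x-x_0)/2}\|d\|\le2|\beta|$. Evaluating at $x_0$ then gives $\beta=\mathcal O(\delta_0)$.

On the sector, define $G_{1/2}$ by integrating along $[x_0,x]$ and along the horizontal ray from $x$. It is bounded for the norm $\sup e^{\operatorname{Re}(x-x_0)/2}\|\cdot\|_{H^2}$. The same equation is therefore a contraction on a ball of radius $\mathcal O(\delta_0)$. By the Lipschitz estimate, its solution agrees with $d$ on the half-line. ∎

**Lemma 2.4.** *Fix $X_0\ge2$. Let $D$ be the sector with vertex $-X_0/\epsilon$ whose edges pass through $\pm i(\ell-R)$. For $R$ large and then $\epsilon$ small, (2.1) has a holomorphic solution $\tilde u$ on $D$ with*
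$$\|\tilde u-2S\cos\theta\|_{H^2}\lesssim|S|^2,\qquad|\tilde u_1-S|\lesssim|S|^3.\tag{2.2}$$
*The implied constants do not depend on $R$ or $\epsilon$.*

*Proof.* Put $\varrho=\epsilon+|x-i\ell|^{-1}+|x+i\ell|^{-1}$. On $D$ we have
$$\varrho\lesssim1/R,\qquad|S|\asymp\varrho e^{-\epsilon\operatorname{Re}x},\qquad|S'|\lesssim\varrho|S|.$$
Also $|x+s\pm i\ell|\asymp|x\pm i\ell|+s$ for $s\ge0$. Hence
$$\int_0^\infty(|S|^m\varrho^n)(x+s)\,ds\lesssim(|S|^m\varrho^{n-1})(x),\qquad m\ge2,\ n\ge0.\tag{2.3}$$

Let $q_2,q_3$ be the trigonometric polynomials without first harmonics that solve
$$(1+\partial_\theta^2)q_2=4c_2\cos^2\theta,\qquad(1+\partial_\theta^2)q_3=4c_2q_2\cos\theta+8c_3\cos^3\theta-2\gamma\cos\theta.$$
We look for $\tilde u=2A\cos\theta+A^2q_2+A^3q_3+r$. Here $A=S+v$, and $r$ is even in $\theta$ with no first harmonics. Since $S''=\epsilon^2S-2S^3$, equation (2.1) becomes
$$\begin{aligned}v''-\epsilon^2v+6S^2v&=-6Sv^2-2v^3+\mathcal O(|A|^5+|A|\|r\|_{H^2}+\|r\|_{H^2}^2),\\r''-Lr&=\mathcal O(|A'|^2+\epsilon^2|A|^2+|A|^4+|A|\|r\|_{H^2}+\|r\|_{H^2}^2).\end{aligned}\tag{2.4}$$
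In the second line, $A''$ has been eliminated by means of the first. The remainders are holomorphic in $(A,A',r)$. We use the norms
$$\|v\|_*=\sup_D\frac{|v|+|v'|/\varrho}{|S|^3},\qquad\|r\|_*=\sup_D\frac{\|r\|_{H^2}}{|S|^2\varrho^2}.$$

The first operator has the right inverse
$$F\mapsto\int_x^{x+\infty}\big(\psi_1(x)\psi_2(s)-\psi_2(x)\psi_1(s)\big)F(s)\,ds,\qquad\psi_1=S',\quad\psi_2=S'\int_{\pm i\ell}^x(S')^{-2}.$$
The kernel does not depend on the choice of sign. For $\pm\operatorname{Im}x\ge0$, we have $|\psi_2|+|\psi_2'|/\varrho\lesssim\varrho^{-2}|S|^{-1}$. By (2.3), $|F|\le|S|^3\varrho^2$ therefore gives $\|v\|_*\lesssim1$.

For the second operator and $|k|\ge2$, integrate the kernels $e^{\pm i|\kappa_k|(x-s)}/(2i|\kappa_k|)$ along the rays $x+e^{\mp i\alpha}\mathbb R_+$, where $\alpha$ is the half-opening of $D$. Treat $k=0$ as in Lemma 2.3. All these kernels decay exponentially, uniformly in $k$ and $\epsilon$. Between $x$ and $s$, the weight $|S|^2\varrho^2$ changes by at most a factor $C(1+|x-s|)^4e^{2\epsilon|x-s|}$. So this right inverse is bounded for $\|r\|_*$.

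On any fixed ball, the resulting map $(v,r)\mapsto(\bar v,\bar r)$ satisfies
$$\|\bar r\|_*\le C+\mathcal O(1/R),\qquad\|\bar v\|_*\le C(1+\|r\|_*)+\mathcal O(1/R).$$
Its Lipschitz constants are $\mathcal O(1/R)$, except that of $\bar v$ with respect to $r$, which is $\mathcal O(1)$. For large $R$, it is thus a contraction on a product of balls, in the norm $c\|v\|_*+\|r\|_*$ with $c$ small. ∎

**Proposition 2.5.** *There are $\alpha\in(0,\pi/4]$ and $R_1>0$ such that, for large $j$, a translate $u$ of $u^j$ has the following properties, with constants independent of $j$.*

1. *It is even in $x$ and in $\theta$, and $u_1=S(1+\mathcal O(\epsilon^2))$ on $\mathbb R$.*
2. *It is holomorphic for $|\operatorname{Im}x|\le\ell+(|\operatorname{Re}x|-R_1)\tan\alpha$, and $\|u\|_{H^2}\lesssim|S|\lesssim1$ there.*
3. *For $z\in D(R_1,\alpha)$, we have $\|u(z-i\ell,\cdot)-u(z+i\ell,\cdot+\pi)\|_{H^2}\lesssim e^{-\operatorname{Re}z/2}$.*

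*Proof.* Choose $X_0\ge2$ with $\operatorname{sech}(X_0/4)<\sigma$, and fix $R$ large. By Lemmas 2.3 and 2.4, $u^j$ extends to $D$ and satisfies (2.2) for $\operatorname{Re}x\ge-X_0/(2\epsilon)$.

If $x_c\le-X_0/(4\epsilon)$, the points $2x_c<-X_0/(4\epsilon)<0$ violate the single-bump condition. Hence $x_c>-X_0/(4\epsilon)$. Since $u^j_1(x_c)>0$, we get $\theta_c=0$ and $(u_1^j)'(x_c)=0$. Cauchy's estimate on a disc of radius $c/\epsilon$ gives $|S'(x_c)|\lesssim\epsilon S(x_c)^3$, so $x_c=\mathcal O(\epsilon)$. Translating by $x_c$ and reflecting proves 1 and 2.

Finally, $S(x+2i\ell)=-S(x)$. The two solutions in 3 therefore have equal tails. They are $\mathcal O(1/R)$, so Lemma 2.3 applies. ∎

## 3. A Banach convolution algebra for the unfolding

### 3.1. The Banach space $\mathcal G$

Let $\Sigma(\varphi,\rho)=\{w:|\operatorname{Im}(we^{-i\varphi})|<\rho\}$. For a compact interval $I\subset[0,\pi/4]$, possibly a point, let $\Sigma(I,\rho)$ be the union of these strips over $\varphi\in I$.

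We denote by $\mathcal G=\mathcal G(I,\rho)$ the space of series $B=\sum_kB_k(w)e^{ik\theta}$ whose coefficients are holomorphic on $\Sigma(I,\rho)$ and satisfy
$$B_{-k}=B_k,\qquad B_k(-w)=-(-1)^kB_k(w),$$
$$\|B\|_\rho:=\sum_k\sup_w|B_k(w)|e^{-\eta|w|}(1+\eta^2|w|^2)<\infty.$$
The weight, with $\eta$ large, is that of [6, 13].

Fix a small $\chi>0$. We call a small complex $\epsilon\neq0$ *admissible* if $|\arg\epsilon-\varphi|\le\pi/2-\chi$ for all $\varphi\in I$.

Suppose that $f(-w)=-\tau f(w)$ and $g(-w)=-\tau'g(w)$, with $\tau,\tau'\in\{\pm1\}$. Put
$$G(v)=f(v)g(w-v),\qquad n_\tau(v)=\frac1{\tau e^{\pi v/\epsilon}-1}.$$
For $w\in\Sigma(\varphi,\rho)$, define
$$(f\star_\epsilon g)(w)=\int_0^wG(v)\,dv+\int_0^{\infty e^{i\varphi}}\Big(n_\tau(v)[G(v)-G(-v)]+n_{\tau'}(v)[G(w-v)-G(w+v)]\Big)dv.\tag{3.1}$$
For $|w|<\rho$ the ray can be rotated, so the definitions for different $\varphi\in I$ agree. The product has the parity belonging to $\tau\tau'$.

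We write $\star_0$ for the first term, which is the ordinary convolution. Both products extend to Fourier series by the Cauchy rule in $k$. We set $B^{\star(n+1)}=B^{\star n}\star_\epsilon B$ and $N_\epsilon(B)=\sum c_nB^{\star n}$.

**Lemma 3.1.** *As bilinear maps on $\mathcal G$, $\star_0$ has norm at most $4\pi/\eta$, and $\star_\epsilon-\star_0$ has norm $\mathcal O(|\epsilon|)$.*

*If $I$ is a point, there are bilinear maps $m_0=\star_0,m_1,m_2,\dots$, independent of $\epsilon$, such that*
$$\|m_n\|\le n!(C/\delta)^n,\qquad\Big\|\star_\epsilon-\sum_{i<n}\epsilon^im_i\Big\|\le n!(C|\epsilon|/\delta)^n,\qquad n\ge1,\tag{3.2}$$
*as maps from $\mathcal G(I,\rho)^2$ to $\mathcal G(I,\rho-\delta)$. The constants are locally uniform in $\rho>0$.*

*Proof.* The bound for $\star_0$ is [6, Proposition 4], whose proof applies on any star-shaped domain.

Multiplied by the weight at $w$, the bracket
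$$H(v):=G(v)-G(-v)=f(v)[g(w-v)+\tau g(w+v)]$$
is at most $2e^{2\eta|v|}\|f\|\|g\|$. On the ray,
$$|n_{-1}(v)|\lesssim e^{-c|v/\epsilon|},\qquad|n_1(v)|\lesssim|\epsilon/v|e^{-c|v/\epsilon|}.$$
If $\tau=1$, then $f$ is odd, and Schwarz's lemma supplies a factor $|v|$. Integrating gives $\mathcal O(|\epsilon|)$. The other bracket is the same with $f$ and $g$ exchanged.

If $w\in\Sigma(\varphi,\rho-\delta)$, then $H$ is odd and holomorphic on $\Sigma(\varphi,\delta)$. Its $i$th Taylor coefficient is $\mathcal O(\delta^{-i})$. On the ray, its Taylor remainder of order $i$ is $\mathcal O((2|v|/\delta)^ie^{2\eta|v|})$. For $i\ge1$, the integral $\int n_\tau(v)v^i\,dv$ is a constant times $\epsilon^{i+1}$, and $\int|n_\tau(v)||v|^ie^{2\eta|v|}|dv|\le i!(C|\epsilon|)^{i+1}$. This gives (3.2). ∎

**Lemma 3.2.** *Let $\epsilon=ih$, $h>0$, be admissible. Let $n\ge1$ be an integer with $nh\in\Sigma(\varphi,\rho)$ and $(-1)^n=\tau\tau'$. Then*
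$$(f\star_\epsilon g)(nh)=2h\sum_{0<m<n,\ (-1)^m=\tau}f(mh)\,g((n-m)h).$$

*Proof.* This is the Abel–Plana formula. Put $w=nh$. The function $n_\tau$ has poles at the points $mh$ with $(-1)^m=\tau$, with residue $ih/\pi$. If $0$ or $w$ is such a point, then $G$ vanishes there. Since $n_\tau(v)+n_\tau(-v)=-1$, the residue theorem shows that the right-hand side equals
$$\int_0^wG(v)\,dv+\int_{\Gamma_+}G(v)n_\tau(v)\,dv+\int_{\Gamma_-}G(v)n_\tau(-v)\,dv.$$
Here $\Gamma_\pm$ runs from $0$ to $w$ in the upper or lower half-plane. Deform $\Gamma_\pm$ into two rays of direction $\pm e^{i\varphi}$, and use $n_\tau(v\pm w)=n_{\tau'}(v)$. The result is (3.1). ∎

### 3.2. The Borel transform of a breather

For the translated breathers of Proposition 2.5 and real $w$, put
$$B^j_k(w)=\frac{e^{\ell w}-(-1)^ke^{-\ell w}}{2\pi}\int_{\mathbb R}u_k^j(x)e^{-iwx}\,dx.\tag{3.3}$$
This transform sends $2S\cos\theta$ to $2\cos\theta$. Let $\Lambda$ denote multiplication of the $k$th coefficient by $\Lambda_k(w)=w^2+1-k^2$.

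**Proposition 3.3.** *The functions $B_k^j$ extend to $\Sigma([0,\alpha],\frac14)$, and $|B_k^j(w)|\le C(1+k^2)^{-1}e^{R_1|w|}$ there. Moreover, $B_1^j(0)\to1$. For large $\eta$ and $j$, $B^j$ solves*
$$\Lambda B-\epsilon^2\partial_\theta^2B=N_\epsilon(B)\tag{3.4}$$
*with $\epsilon=\epsilon_j$.*

*Proof.* By Proposition 2.5(2), we can shift contours to get
$$2\pi B^j(w,\theta)=\int_{\Gamma_+}u^j(z-i\ell,\theta)e^{-iwz}dz-\int_{\Gamma_-}u^j(z+i\ell,\theta+\pi)e^{-iwz}dz.$$
Here $\Gamma_\pm$ follows the real axis, except for the upper or lower semicircle of radius $R_1$. The semicircles contribute entire functions with the stated bound.

On the rays, the two integrands combine into the difference in Proposition 2.5(3); on the left ray we use evenness. We may therefore turn the rays into $\pm(R_1+e^{-i\varphi}\mathbb R_+)$ with $\varphi\in[0,\alpha]$. Since $\frac12\cos\varphi>\frac14$, this gives the extension and the bound on $\Sigma(\varphi,\frac14)$. The limit of $B_1^j(0)$ follows from Proposition 2.5(1).

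Consider two Fourier coefficients with transforms $f$ and $g$. By the convolution theorem, the transform of their product is
$$\int_{\mathbb R}\frac{(e^{\ell w}-\tau\tau'e^{-\ell w})\,G(v)\,dv}{(e^{\ell v}-\tau e^{-\ell v})(e^{\ell(w-v)}-\tau'e^{-\ell(w-v)})}=\int_{\mathbb R}G(v)\big[1+n_\tau(v)+n_{\tau'}(w-v)\big]dv.$$
Using $n_\tau(v)+n_\tau(-v)=-1$, this is (3.1) with $\varphi=0$.

The norms $\|B^j\|_{1/4}$ are bounded uniformly in $j$ and in $\eta\ge2R_1$. By Lemma 3.1, $N_\epsilon(B^j)$ converges when $\eta$ and $j$ are large. Thus (2.1) gives (3.4) for real $w$, and then everywhere by analytic continuation. ∎

By Montel's theorem, a subsequence of $B^j$ converges to a limit $B^*$ in $\mathcal G([0,\alpha],\rho)$ for every $\rho<\frac14$. The limit satisfies the same bound, and
$$\Lambda B^*=N_0(B^*),\qquad B_1^*(0)=1.$$

## 4. The unfolded equation in the Borel plane

Fix an integer $K\ge2$, and put $w_k=\sqrt{k^2-1}$ for $k\ge1$. Choose $0<\varphi_1<\varphi_2\le\alpha$ and $\rho_0<\rho_1<\frac14$ with
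$$w_K\sin\varphi_2<\rho_0<\rho_1<w_{K+1}\sin\varphi_1.$$
Take $\chi<(\varphi_2-\varphi_1)/2$. In this section, $I$ is $\{\varphi_1\}$, $\{\varphi_2\}$ or $[\varphi_1,\varphi_2]$, and $\rho\in[\rho_0,\rho_1]$.

The zeros of the $\Lambda_k$ in $\Sigma=\Sigma(I,\rho)$ are exactly $\pm w_1,\dots,\pm w_K$. Let $\Omega$ be an open rectangle, centered at $0$, which contains these points and whose closure lies in all the domains $\Sigma$. Then
$$|\Lambda_k(w)|\ge c(1+k^2+|w|^2)\quad\text{on }\Sigma\setminus\Omega.\tag{4.1}$$
Let $\mathcal G^-$ be defined like $\mathcal G$, with the additional weight $(1+k^2)^{-1}$ in the norm.

### 4.1. The linearized equation

The derivative of $N_0$ at $B^*$ is $B\mapsto M\star_0B$, where $M=\sum_{n\ge2}nc_n(B^*)^{\star(n-1)}$. The norm of $M$ stays bounded as $\eta\to\infty$.

**Lemma 4.1.** *Let $\eta$ be large. There are $e_1,\dots,e_K\in\mathcal G$, polynomial in $w$ and $e^{\pm i\theta}$, such that*
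$$\Lambda B-M\star_0B-\sum_{i=1}^KC_ie_i=F\tag{4.2}$$
*has a unique solution $(B,\mathbf C)\in\mathcal G\times\mathbb C^K$ for every $F\in\mathcal G^-$. The $e_i$ and the bound on the solution operator do not depend on $I$ or $\rho$.*

*Proof.* *Step 1: power series.* Write $B=\sum_{m\ge1}b_m(\theta)w^{m-1}/(m-1)!$. Then $\star_0$ becomes the product of the series $\sum b_mX^m$, and $b_m$ contains only harmonics $k\equiv m\pmod 2$. The $m$th coefficient of $\Lambda B$ is $(1+\partial_\theta^2)b_m+(m-1)(m-2)b_{m-2}$. For $B^*$, this gives $b_1^*=2\cos\theta$ and $b_2^*=q_2$.

Suppose that $\Lambda B=M\star_0B$, and let $b_m$ be the first nonzero coefficient. Order $m$ shows that $m$ is odd and that, after scaling, $b_m=2\cos\theta$. Order $m+1$ gives $b_{m+1}=2q_2$. The first harmonic at order $m+2$ gives $m(m+1)=3\gamma=6$, which is impossible for odd $m$. So $\Lambda-M\star_0$ is injective.

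*Step 2: the rectangle.* Consider the analogues of $\mathcal G$ and $\mathcal G^-$ for functions holomorphic on $\Omega$ and continuous on $\overline\Omega$. Between them, $\Lambda$ is bounded and injective. Its range is the kernel of $\Pi F:=(F_k(w_k))_{1\le k\le K}$.

The operator $M\star_0$ is compact. Indeed, each coefficient of $M\star_0B$ has a bounded derivative, and $(1+k^2)^{-1}\to0$. Hence $\Lambda-M\star_0$ is injective, with closed range of codimension $K$. Polynomials are dense, so we can choose $e_1,\dots,e_K$ spanning a complement. This proves the assertion on $\Omega$.

*Step 3: the domain $\Sigma$.* Let $(TH)_k$ be the quotient by $\Lambda_k$ of $H_k$ minus its interpolation polynomial at the zeros of $\Lambda_k$ in $\Sigma$. By (4.1) and the maximum principle, $T:\mathcal G^-\to\mathcal G$ is bounded. Equation (4.2) is equivalent to
$$B=TH,\qquad\Pi H=0,\qquad H:=M\star_0B+\sum C_ie_i+F.$$
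The operator $B\mapsto T(M\star_0B)$ is compact, by (4.1) and the Arzelà–Ascoli theorem. So this system is Fredholm of index zero. It is injective by Step 2, hence invertible.

Finally, Step 2 bounds $\mathbf C$ and $B|_\Omega$ in terms of $F$. Outside $\Omega$, we use (4.1) in (4.2). For large $\eta$, the resulting term $4\pi(c\eta)^{-1}\|M\|_\rho\|B\|_\rho$ can be absorbed. This gives the uniform bound. ∎

### 4.2. The obstruction $\mathbf C(\epsilon)$

Consider the modified equation
$$\Lambda B-\epsilon^2\partial_\theta^2B=N_\epsilon(B)+\sum_{i=1}^KC_ie_i.\tag{4.3}$$
For $\widetilde B=B-B^*$, it has the form (4.2) with
$$F=N_\epsilon(B)-N_0(B^*)-M\star_0\widetilde B+\epsilon^2\partial_\theta^2B.$$
By Lemma 3.1, $F$ has size $\mathcal O(|\epsilon|+\|\widetilde B\|^2)$ and Lipschitz constant $\mathcal O(|\epsilon|+\|\widetilde B\|)$.

The contraction principle therefore gives a unique solution $(B(\epsilon),\mathbf C(\epsilon))$ in a fixed ball around $(B^*,0)$. It is holomorphic in admissible $\epsilon$ and tends to $(B^*,0)$ as $\epsilon\to0$. By uniqueness and Proposition 3.3,
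$$\mathbf C(\epsilon_j)=0\quad\text{for all large }j\text{ in the subsequence}.\tag{4.4}$$

**Proposition 4.2.** *$\mathbf C(\epsilon)$ vanishes identically.*

*Proof.* For real $\epsilon$, the solution for $I=[\varphi_1,\varphi_2]$ restricts to the solutions for $I=\{\varphi_1\}$ and $I=\{\varphi_2\}$. The functions $\mathbf C$ for these two directions thus form one holomorphic function on a sector of opening $\pi+\varphi_2-\varphi_1-2\chi>\pi$. By Watson's lemma [4, Proposition 11], such a function vanishes if it is $\mathcal O(e^{-c/|\epsilon|})$. We prove this bound for each of the two directions.

*A Gevrey-1 formal solution.* On formal series $Y=\sum\epsilon^nY_n$, we use the Nagumo-type norm
$$|||Y|||=\sum_n\frac{r^n}{n!}\|Y_n\|_{(n)},\qquad\|Y_n\|_{(n)}=\sup_{\rho_0\le\rho<\rho_1}(\rho_1-\rho)^n\|Y_n\|_\rho.$$
Let $n=i+k+l$ with $i\ge1$, and apply (3.2) with $\delta=(\rho_1-\rho)i/n$. We have $(n/i)^i\le\binom ni$ and $(n/(n-i))^{n-i}\le e^i$. Hence
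$$\|m_i(Y_k,Z_l)\|_{(n)}\le(eC)^i\frac{n!}{k!\,l!}\|Y_k\|_{(k)}\|Z_l\|_{(l)}.$$
So the formal product $\sum\epsilon^im_i$ differs from $\star_0$ by $\mathcal O(r)$ in this norm. Multiplication by $\epsilon^2$ has norm $\mathcal O(r^2)$. The solution operator of Lemma 4.1 is bounded, because its bound is uniform in $\rho$.

For small $r$, the same contraction argument gives a formal solution $(\widehat B,\widehat{\mathbf C})$ of (4.3), at distance $\mathcal O(r)$ from $(B^*,0)$.

*Truncation.* Put $\delta=(\rho_1-\rho_0)/2$ and $n=\lfloor c/|\epsilon|\rfloor$. Let $Y^{[n]}=\sum_{k\le n}\epsilon^kY_k$. If $c$ is small, then for $k\le n+1$,
$$\|\epsilon^kY_k\|_{\rho_0+\delta}\le2^{-k}\frac{r^k}{k!}\|Y_k\|_{(k)},\qquad k!(C|\epsilon|/\delta)^k\le2^{-k}.$$
By (3.2), $Y^{[n]}\star_\epsilon Z^{[n]}$ then differs from the truncated formal product by $\mathcal O(2^{-n})|||Y|||\,|||Z|||$ in $\|\cdot\|_{\rho_0}$. We apply this inductively to the powers of $\widehat B$ and sum the series for $N$. It follows that $(\widehat B^{[n]},\widehat{\mathbf C}^{[n]})$ solves the fixed-point equation up to $\mathcal O(2^{-n})$. Therefore
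$$\mathbf C(\epsilon)=\widehat{\mathbf C}^{[n]}+\mathcal O(2^{-n}).$$
If $\widehat{\mathbf C}$ had a first nonzero coefficient $\widehat{\mathbf C}_k$, the right-hand side would be $\epsilon^k\widehat{\mathbf C}_k+\mathcal O(\epsilon^{k+1})$. This contradicts (4.4). So $\widehat{\mathbf C}=0$, and $\mathbf C$ is exponentially small. ∎

### 4.3. Completing the proof of Theorem 1.2

Take $I=\{\varphi_2\}$. Then $\epsilon=ih$ is admissible for small $h>0$, and $B=B(ih)$ solves (3.4) by Proposition 4.2. Put $\lambda=-h^2$ and
$$y_{n,k}=2hB_k(nh),\qquad n\ge1,\quad nh\le w_K,\quad k\equiv n\pmod2.$$
By Lemma 3.2,
$$\big(1-k^2-(n^2-k^2)\lambda\big)y_{n,k}=\text{the coefficient of }X^ne^{ik\theta}\text{ in }N\Big(\sum y_{m,l}X^me^{il\theta}\Big).$$
This is (1.3), with $n=a+b$ and $k=a-b$. For irrational $\lambda$, the factor on the left vanishes only when $n=|k|=1$. Induction on $n$ then gives $y_{n,k}=0$ for $|k|>n$, and
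$$U_{a,b}(-h^2)=\frac{2hB_{a-b}((a+b)h)}{(2hB_1(h))^{a+b}}.$$
Since $B_1(h)\to1$, there is an $h_0>0$, depending only on $K$ and $V$, such that the right-hand side is continuous in $h$ for $0<h<h_0$ and $(a+b)h<w_K$. So $U_{a,b}$ has no pole there. As $K$ is arbitrary, (R) follows. ∎

## 5. Resonances and $p$-adic integrality

In this section, $W=2V$ is a polynomial in $\zeta=u$ or a Laurent polynomial in $\zeta=e^u$. We assume that its coefficients lie in a number field $\mathbb K$ and that (R) holds.

Put $t=u$ in the first case and $t=e^u-1$ in the second. Let $y=\sqrt W=t+\cdots\in\mathbb K[[t]]$. Let $X$ be the smooth projective curve with function field $\mathbb K(\zeta,y)$. The expansion in $t$ defines a point $o\in X$, at which $t$ is a local parameter.

The series $f(P)=U(P,0)$ solves $(P\partial_P)^2f=V'(f)$. Under the substitution $u=f(P)$, the operator $P\partial_P$ therefore becomes
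$$\partial:=y\,\frac d{du}.$$
We use the parameter $\nu=4(1-\lambda)$, for which
$$d_{a,b}=1-(a+b)^2+ab\,\nu.$$
At $\nu=0$ we have $U=f(P+Q)$. The resonances in (R) are close to $\nu=4$ in the real sense. However, they are close to $\nu=0$ in the $p$-adic sense when $a+b\equiv\pm1\pmod p$.

### 5.1. Integrality of the Taylor coefficients

Let $F=P\,\partial_QU(P,0)$, viewed as a series in $t$. By (1.3),
$$\partial^2F-V''(u)F=\nu(\partial F-F).\tag{5.1}$$
Write $F=\sum_{i\ge0}\nu^iF_i$. Then $F_0=y$.

We call a series in $\mathbb K((t))$ *almost integral* if it has the following property. For every $J$, and for all but finitely many primes $\mathfrak p$ of $\mathbb K$, its coefficients up to order $Jp$ are $\mathfrak p$-integral. Here $p$ is the rational prime below $\mathfrak p$. Such series form a ring that contains $\mathbb K(X)$ and is stable under $\partial$.

**Lemma 5.1.** *Every $F_i$ is almost integral.*

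*Proof.* Fix $i$ and $J$, and put $m_0=16J+5i+1$. Let $p$ be large. Let $\mathfrak o$ be the ring of $\mathfrak p$-integers, and normalize the absolute value by $|p|=1/p$.

*Step 1: a recursion.* Put $A=P+Q$, $z=PQ/A^2$, $s=\nu z$ and $\delta=z\partial_z$. Since $U$ is symmetric, its part of degree $n$ is $A^n$ times a polynomial in $z$ of degree at most $n/2$. Substitute $u=f(A)$, so that $A\partial_A=\partial$. Then
$$P\partial_P\,Q\partial_Q=\Delta:=\delta(\partial-\delta)+z(\partial-2\delta)(\partial-2\delta-1).$$
Write $U=u+Z$ with $Z=\sum_{n\ge2}Z_nt^n$. Each $Z_n\in z\mathbb K(\nu)[z]$ has degree at most $n/2$. Equation (1.3) becomes
$$(1-\partial^2+\nu\Delta)Z=-s(\partial y-y)+(1-V''(u))Z-\sum_{l\ge2}V^{(l+1)}(u)\frac{Z^l}{l!}.$$
The series $y$, $\partial t$ and $V^{(l)}(u)$ lie in $\mathfrak o[[t]]$. The coefficient of $t^n$ reads
$$L_nZ_n=G_n,\qquad L_n=1-n^2+\nu\delta(n-\delta)+s(n-2\delta)(n-2\delta-1),$$
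where $G_n$ involves only $Z_2,\dots,Z_{n-1}$.

Identify a polynomial $H(z)$ of degree at most $n/2$ with $A^nH$. Then $L_n$ multiplies the coefficient of $P^aQ^b$ by $d_{a,b}$. This change of basis is invertible over $\mathbb Z$.

*Step 2: a norm.* Call $n\in[2,Jp]$ *resonant* if $n\equiv\pm1\pmod p$. For resonant $n$, put
$$\nu_{n,k}=\frac{4(n^2-1)}{n^2-k^2},\qquad2\le k\le2m_0+1,\quad k\equiv n\pmod2.$$
This is the zero of $d_{a,b}$ for $a+b=n$ and $a-b=k$. For fixed $n$, the $m_0$ numbers $\nu_{n,k}/p$ are units and are distinct modulo $p$. By (R), $Z_2,\dots,Z_n$ are regular at $\nu_{n,k}$.

Let $\nu_*$ range over $0$ and all the $\nu_{n,k}$. For $r\in\mathbb K(\nu)$, let $\|r\|$ be the largest of the Gauss norms of $\tau\mapsto r(\nu_*+p^5\tau)$. For polynomials in $z$, take the maximum over the coefficients. Then $\|\nu\|=\|s\|=1/p$. If $r$ has no pole in the disc $|\nu-\nu_*|\le p^{-5}$, then $\|r\|$ bounds its values there, and Cauchy's estimates hold.

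Let $2\le a+b\le Jp$. Then $d_{a,b}(\nu_*)$ is a unit times an integer of ordinary size less than $p^5$. So either it is zero, or $|d_{a,b}(\nu_*)|\ge p^{-4}$. Thus $d_{a,b}$ can vanish in such a disc only at its center. Since $|ab|\ge p^{-2}$ when $ab\neq0$, we also get
$$\|L_n^{-1}\|\le p^7.\tag{5.2}$$

*Step 3: induction.* Call a polynomial in $z$ *$m$-integral* if it equals $H+E$ with $H\in s\,\mathfrak o[s,\nu]$ and $\|E\|\le p^{-m}$. We may take $H$ of total degree less than $m$.

Suppose that $Z_2,\dots,Z_{n-1}$ are $m$-integral, with $1\le m\le m_0$. Then so is $G_n$. Indeed, $l!$ is a unit for $l<p$, while the terms $Z^l/l!$ with $l\ge p$ contribute at most $p^{-l+l/(p-1)}\le p^{-m_0}$.

If $n$ is not resonant, then $1-n^2$ is a unit. The rest of $L_n$ preserves $s\,\mathfrak o[s,\nu]$ and has norm at most $1/p$. The Neumann series shows that $Z_n$ is $m$-integral.

Now let $n$ be resonant, and write $G_n=H+E$. For $1\le l\le m_0$,
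$$L_ns^l=(n-2l)(n-2l-1)s^{l+1}+\big(1-n^2+l(n-l)\nu\big)s^l,$$
and the first coefficient is a unit. Successive division therefore gives
$$H=L_n\widetilde H+s\,c(\nu),\qquad\widetilde H\in s\,\mathfrak o[s,\nu],\quad c\in\mathfrak o[\nu],$$
where $\widetilde H$ and $c$ have degree less than $m$. Thus
$$L_n(Z_n-\widetilde H)=s\,c(\nu)+E.\tag{5.3}$$

Take the coefficient of $P^aQ^b$ in (5.3) at $\nu=\nu_{n,a-b}$. The left-hand side vanishes, because $Z_n$ is regular there. By Step 2, $E$ has no pole in the surrounding disc. Hence
$$\Big|\binom{n-2}{a-1}\nu\,c(\nu)\Big|\le p^{-m}.$$
Since $n<p^2$, the binomial coefficient is not divisible by $p^2$. So $|c(\nu_{n,k})|\le p^{2-m}$ for all $m_0$ values of $k$.

The nodes $\nu_{n,k}/p$ are distinct modulo $p$. By Lagrange interpolation, all coefficients of $c(p\tau)$ satisfy the same bound. Therefore $\|s\,c\|\le p^{1-m}$. By (5.2) and (5.3), $Z_n$ is $(m-8)$-integral.

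*Step 4: conclusion.* At most $2J$ values of $n$ are resonant. So every $Z_n$ with $n\le Jp$ is $(5i+1)$-integral. It has no pole in the disc $|\nu|\le p^{-5}$. By Cauchy's estimate, its coefficient of $\nu^i$ is integral. Finally, $F=y+\partial_zZ|_{z=0}$. ∎

### 5.2. Algebraicity

We use the following theorem of André [1]; see also [7, Section 2].

> *A differential one-form on a smooth algebraic variety over a number field is exact if its reduction modulo almost every prime is exact.*

**Proposition 5.2.** *Every $F_i$ belongs to $\mathbb K(X)$, and $y\,du$ is exact on $X$.*

*Proof.* We first show that an almost integral series $Y$ lies in $\mathbb K(X)$ whenever $dY$ is a rational differential on $X$.

Write $dY=\sum\beta_nt^n\,dt/t$. For almost all $\mathfrak p$, we have $\beta_{jp}\equiv0$ for all $j\le J$. The Cartier operator sends the reduction of $dY$ to $\sum\bar\beta_{jp}^{1/p}t^j\,dt/t$. This differential vanishes to order at least $J$ at $o$, and its polar divisor is bounded by that of $dY$. It is therefore zero if $J$ is large in terms of the genus and that divisor. The kernel of the Cartier operator consists of the exact differentials. André's theorem, applied on an affine part of $X$, gives the claim.

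Now put $Y_i=y\,\partial F_i-F_i\,\partial y$, which is almost integral. Since $\partial^2y=V''y$, equation (5.1) gives
$$dY_i=(\partial F_{i-1}-F_{i-1})\,du,\qquad d(F_i/y)=Y_i\,du/y^3.$$
By induction, $Y_i$ and $F_i$ lie in $\mathbb K(X)$. For $i=1$, we obtain $y\,du=d(V-Y_1)$. ∎

## 6. Classification of the potentials

We keep the assumptions of Section 5. In addition, $W$ now has at most double zeros. In the polynomial case, it has degree $q\ge3$. In the exponential case, its extreme degrees in $\zeta$ are $\pm q$. We view $X$ as a compact Riemann surface, and primes denote $d/du$.

### 6.1. Reduction to three polynomials

We call the points of $X$ above the double zeros of $W$ *vacua*, and the poles of $y$ *infinite points*. The form $du/y$ has simple poles at the vacua and is holomorphic elsewhere. It can vanish only at infinite points.

**Lemma 6.1.** *For $0<|\nu|<1$, $F$ extends to a meromorphic function on $X$, with poles only at vacua and infinite points. At each vacuum, the residue of $du/y$ is $\pm1$ and equals the order of $F$.*

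*Proof.* Equation (5.1) is singular only at vacua and infinite points. At a vacuum, $\partial$ has a simple zero. At an infinite point, $V''=\mathcal O(x^{-2})$, where $x=\int du/y$ is normalized to vanish there. So all singularities are regular.

The exponents at $o$ are $1$ and $\nu-1$. Thus $F$ is a convergent Frobenius series, holomorphic in $|\nu|<1$. Its continuation along any loop is also holomorphic in $\nu$, and has the same Taylor coefficients $F_i$ by Proposition 5.2. Hence $F$ is single-valued, and therefore meromorphic.

At a vacuum with residue $1/m$, we have $V''=m^2$. The order $j\in\mathbb Z$ of $F$ satisfies
$$(mj)^2-m^2=\nu(mj-1).$$
Some $j$ occurs for two values of $\nu$, which gives $m^2=1$. The equation then reads $(mj-1)(mj+1-\nu)=0$, so $j=1/m$. ∎

**Proposition 6.2.** *In the exponential case, $W=2q^{-2}(\cosh qu-1)$. In the polynomial case, up to scaling, $W$ is one of*
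$$u^2(1+u)^2,\qquad u^2(1+4u^2),\qquad u^2(1+4u).\tag{6.1}$$

*Proof.* Let $P=\exp\int du/y$.

*Case 1: $W$ is a square in $\mathbb C(\zeta)$.* Then $X$ is the $\zeta$-sphere, and $P$ is rational by Lemma 6.1.

In the polynomial case, there are $q/2$ vacua, so $P$ has degree $q/4$. It takes its value at $\infty$ with multiplicity $q/2-1$. Hence $q=4$.

In the exponential case, there are $q$ vacua, so $P$ has degree $q/2$. It takes its values at $0$ and $\infty$ with multiplicity $q/2$. Hence $P$ is a Möbius function of $\zeta^{q/2}$, and $y=P/P'$ is a combination of $\zeta^{q/2}$, $1$ and $\zeta^{-q/2}$. The constant term vanishes because $y\,du$ is exact. So $W''-q^2W$ is constant. Together with $W=u^2+\mathcal O(u^3)$, this gives the claim.

*Case 2: $W$ is not a square.* Let $\iota$ be the involution $y\mapsto-y$ of $X$. By (5.1), both $P^{-\nu/2}F$ and $P^{\nu/2}(F\circ\iota)$ solve
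$$\partial^2\Psi=(V''+E)\Psi,\qquad E=\nu^2/4-\nu.$$
Their product $\Phi$ is nonzero and invariant under $\iota$. By Lemma 6.1 it is regular at the vacua, so it is a (Laurent) polynomial in $\zeta$. The third-order equation for a product of two solutions reads
$$\mathcal T\Phi=4E\Phi',\qquad\mathcal T\Phi:=W\Phi'''+\tfrac32W'\Phi''-\tfrac32W''\Phi'-W'''\Phi.$$
Up to the leading coefficient of $W$, the top term of $\mathcal T\zeta^l$ in the two cases is
$$(l-q)(l+\tfrac q2-1)(l+2q-2)\,\zeta^{l+q-3},\qquad(l-q)(l+\tfrac q2)(l+2q)\,\zeta^{l+q}.\tag{6.2}$$
In the exponential case, a symmetric formula holds for the bottom term. Hence all degrees occurring in $\Phi$ lie in $[-q,q]$.

On this finite-dimensional space, $\mathcal T-4E\,d/du$ has a kernel for infinitely many $E$. It therefore has a kernel vector $\sum_{i=0}^g\Phi_iE^{g-i}$ that is polynomial in $E$, with $\Phi_0\ne0$. Comparing powers of $E$ and normalizing, we obtain the Lenard recursion of finite-gap theory:
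$$\Phi_0=1,\qquad4\Phi_{i+1}'=\mathcal T\Phi_i,\qquad\Phi_{g+1}=0.$$

In the polynomial case, (6.2) shows that the degree of $\Phi_i$ grows by $q-2$ at each step until it equals $q$. The recursion terminates, so $q-2$ divides $q$. Thus $q\in\{3,4\}$.

In the exponential case, $\Phi_1=-W''/4+\text{const}$ and $\mathcal TW=0$. The degrees of $\widetilde\Phi=\Phi_1+q^2W/4$ lie strictly between $-q$ and $q$. Those of $\mathcal T\widetilde\Phi=4\Phi_2'$ lie in $[-q,q]$. By (6.2), $\widetilde\Phi$ is constant. So $W''-q^2W$ is again constant.

*Degrees three and four.* A cubic $W$ scales to $u^2(1+4u)$. For $W=u^2(1+\alpha u+\beta u^2)$ with $\beta\neq0$, the residue of $y\,du$ at an infinite point is a nonzero multiple of $\alpha(\alpha^2-4\beta)$. It vanishes by Proposition 5.2. This leaves the first two entries of (6.1). ∎

### 6.2. The three remaining polynomials

**Lemma 6.3.** *None of the polynomials (6.1) has property (R).*

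*Proof.* In the three cases, $N$ is $-3u^2-2u^3$, $-8u^3$ and $-6u^2$. The corresponding series $f(Q)$ are
$$\frac Q{1-Q},\qquad\frac Q{1-Q^2},\qquad\frac Q{(1-Q)^2}.$$

Suppose that (R) holds. Take a large prime $p$, and put $b=p-3$ and $\lambda=-2/(pb)$. Then $d_{p,b}=0$, and (1.3) holds with finite coefficients up to bidegree $(p,b)$. We work modulo $Q^{b+1}$. We write $[\cdot]_b$ for the coefficient of $Q^b$, and $\partial=Q\partial_Q$.

For $1\le i<p$ and $1\le j\le b$, the divisor
$$d_{i,j}=1-(i-j)^2+\frac{8ij}{pb}$$
has $p$-adic valuation $-1$. Since $f$ has integer coefficients, induction gives $U_{i,j}\equiv0\pmod p$ in this range.

Next, $d_{p,j}=-(j-b)(j-b+\mu)$, where
$$\mu=b-\frac{p^2-1}b\equiv-\frac{10}3\pmod p.$$
The row $Y=\sum_jU_{p,j}Q^j$ therefore satisfies
$$-(\partial-b)(\partial-b+\mu)Y-N'(f)Y=\mathcal R.$$
Here $\mathcal R$ involves only the rows $i<p$, and
$$\mathcal R\equiv\sum_{l\ge2}[f^l]_p\,\frac{N^{(l)}(f)}{l!}\pmod p.$$
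Multiply by a power series $g$ and take the coefficient of $Q^b$. Since $[g\,(\partial-b)Y]_b=-[Y\,\partial g]_b$, we find that
$$[g\mathcal R]_b=0\quad\text{whenever}\quad(\partial^2-\mu\partial+N'(f))g=0.\tag{6.3}$$

Put $v=Q/(1-Q)$. The equation $(\partial^2-\mu\partial)g=r(r+1)v(1+v)g$ has the solution $g=\sum_{l=0}^rg_lv^l$, where
$$g_r=1,\qquad\big(r(r+1)-l(l+1)\big)g_l=(l+1)(l+1-\mu)g_{l+1}.$$
For $r=2,3$, these coefficients are $p$-integral. Also $[v^l]_b=\binom{b-1}{l-1}$, which is congruent to $1,-4,10$ for $l=1,2,3$.

*First polynomial.* Here $-N'(f)=6v(1+v)$, so $g\equiv v^2+\frac83v+\frac{52}{27}$. From $[f^2]_p\equiv-1$ and $[f^3]_p\equiv1$, we get $\mathcal R\equiv1+6v$. Thus
$$[g\mathcal R]_b\equiv6\cdot10-17\cdot4+\tfrac{128}9=\tfrac{56}9.$$

*Second polynomial.* With $\tilde v=Q^2/(1-Q^2)$, we have $-N'(f)=24\tilde v(1+\tilde v)$. The same formulas apply in the variable $Q^2$, with $\mu/2$ and $b/2$ in place of $\mu$ and $b$. So $g\equiv\tilde v^2+\frac{11}6\tilde v+g_0$. From $[f^2]_p=0$ and $[f^3]_p=(p^2-1)/8$, we get $\mathcal R\equiv1$. Thus
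$$[g\mathcal R]_b\equiv-\tfrac52+\tfrac{11}6=-\tfrac23.$$

*Third polynomial.* Here $-N'(f)=12v(1+v)$, so $g\equiv v^3+\frac{19}6v^2+\frac{152}{45}v+g_0$. We need $\mathcal R$ modulo $p^2$. For $1\le i<p$ and $1\le j\le b$, we have $[N(U)]_{i,j}\equiv-12ij\pmod p$. The $i$th row of $U$ is therefore $U_i\equiv i-\frac32pb\,v\pmod{p^2}$. Hence
$$\mathcal R=-6\sum_{i=1}^{p-1}U_iU_{p-i}\equiv p\pmod{p^2},$$
and
$$p^{-1}[g\mathcal R]_b\equiv10-\tfrac{38}3+\tfrac{152}{45}=\tfrac{32}{45}.$$

In each case, this contradicts (6.3) for large $p$. ∎

### 6.3. Completing the proof of Theorem 1.3

For algebraic coefficients, the theorem follows from Proposition 6.2 and Lemma 6.3.

In general, (R) states that certain Laurent coefficients of the $U_{a,b}$ at rational points vanish. These coefficients are polynomials over $\mathbb Q$ in the coefficients of $W$. Let $\mathcal A\subset\mathbb C$ be the $\mathbb Q$-algebra generated by the coefficients of $W$, its roots in $\zeta$, the inverses of its nonzero coefficients, and the inverses of the differences of its distinct roots.

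By the Nullstellensatz, there is a homomorphism $\mathcal A\to\overline{\mathbb Q}$. It preserves (R), the normalization of $W$, the multiplicities of the zeros, and the set of monomials occurring in $W$. In the polynomial case, the result for algebraic coefficients gives a contradiction. In the exponential case, it shows that $W$ involves only $e^{\pm qu}$ and $1$. The normalization then gives $V=q^{-2}(\cosh qu-1)$.

This proves Theorem 1.3, and with it Theorem 1.1. ∎

## References

1. Y. André. *G-functions and Geometry*. Vieweg, 1989.
2. I. Ya. Aref'eva and V. E. Korepin. *JETP Lett.* 20 (1974), 312.
3. I. Baldomá, M. J. Capiński, M. Guardia and T. M. Seara. Breakdown of heteroclinic connections in the analytic Hopf-zero singularity: rigorous computation of the Stokes constant. arXiv:2206.13840.
4. W. Balser. *Formal Power Series and Linear Systems of Meromorphic Ordinary Differential Equations*. Springer, 2000.
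5. B. Birnir, H. P. McKean and A. Weinstein. The rigidity of sine-Gordon breathers. *Comm. Pure Appl. Math.* 47 (1994).
6. P. Bonckaert and P. De Maesschalck. Gevrey normal forms of vector fields with one zero eigenvalue. *J. Math. Anal. Appl.* 344 (2008), 301–321.
7. A. Chambert-Loir. Théorèmes d'algébricité en géométrie diophantienne. Séminaire Bourbaki, exposé 886 (2001). arXiv:math/0103192.
8. J. Denzler. Nonpersistence of breather families for the perturbed sine Gordon equation. *Comm. Math. Phys.* 158 (1993); Second order nonpersistence of the sine Gordon breather under an exceptional perturbation. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 12 (1995).
9. O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng. On small breathers of nonlinear Klein–Gordon equations via exponentially small homoclinic splitting. *Invent. Math.* 240 (2025), 661–777.
10. S. Kichenassamy. Breather solutions of the nonlinear wave equation. *Comm. Pure Appl. Math.* 44 (1991).
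11. M. Klimeš. Confluence of singularities of non-linear differential equations via Borel–Laplace transformations. arXiv:1307.8383.
12. M. Kowalczyk, Y. Martel and C. Muñoz. Nonexistence of small, odd breathers for a class of nonlinear wave equations. *Lett. Math. Phys.* 107 (2017).
13. K. U. Kristiansen. A geometric approach to inner problems associated with exponentially small splitting phenomena in local bifurcations. arXiv preprint, June 2026.
14. K. U. Kristiansen and P. Szmolyan. Analytic weak-stable manifolds in unfoldings of saddle-nodes. *Nonlinearity* 38 (2025), 025019.
15. C. Rousseau. The equivalence problem in analytic dynamics for 1-resonance. arXiv:2011.12456.
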